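\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,fullpage,thmtools,thm-restate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}

\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Hmod}{\mathrm{H}_1(\F;\Z/2)}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Equations with basis constraints]{Equations with basis constraints and\\ primitive length in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is decidable whether a finite system of equations over the free group $\F_n$ has a solution in which prescribed tuples of variables are bases. For $n\geq 3$ the set of bases is not first-order definable, so these constraints cannot be expressed by equations. It follows that the primitive length of an element of $\F_n$ is computable, which answers a question of Bardakov, Shpilrain, and Tolstykh. The proof cuts a solution into boundedly many arcs, marks the arcs with words that cannot be read in small proper free factors, and uses the marks to apply an automorphism to one part of the solution.
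\end{abstract}

\maketitle

\section{Introduction}

Let $\F=\F_n$ be the free group of rank $n\geq 2$, and let $\mathcal C^{\mathrm{prim}}$ be the set of its primitive elements, that is, the elements which belong to some basis. The \emph{primitive length} of $w\in\F$ is the least number of primitive elements whose product is $w$. It is the distance from $1$ to $w$ in the locally infinite graph $\Cay(\F,\mathcal C^{\mathrm{prim}})$.

A good deal is known about the coarse geometry of this graph. It has infinite diameter \cite{BST}, it is not hyperbolic \cite{Eas}, and it contains quasi-isometric copies of $\Z^m$ for all $m$ (see \cite{BM}, \cite{CDGPW}). Much less is known about exact distances. Bardakov, Shpilrain, and Tolstykh asked the following in 2003.

\begin{question}[{\cite[Problem 1]{BST}}]\label{q:main}
Is there an algorithm which computes the primitive length of an element of $\F_n$?
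\end{question}

\noindent Whitehead's algorithm \cite{Whi} recognizes the elements of primitive length one. For $n=2$ the answer is \emph{yes}: by a theorem of Nielsen, $(x,y)$ is a basis exactly when $[x,y]$ is conjugate to $[a_1,a_2]^{\pm1}$, so Makanin's algorithm for equations \cite{Mak1} applies. For $n\geq3$ this approach fails, because $\mathcal C^{\mathrm{prim}}$ is not first-order definable (see \cite{KM2}, which builds on work of Bestvina and Feighn). To our knowledge, it was not known how to recognize a product of two primitive elements of $\F_3$.

We answer Question \ref{q:main} by extending Makanin's theorem. A \emph{constrained system} is a finite system of equations with coefficients in $\F_n$, together with finitely many constraints of the following two kinds:
\begin{itemize}
\item a given $n$-tuple of variables is a basis of $\F_n$;
\item a given variable lies in the subgroup generated by a given part of one of these tuples.
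\end{itemize}

\begin{restatable}{thm}{mainthm}\label{thm:main}
For each $n\geq2$ there is an algorithm which decides whether a constrained system has a solution in $\F_n$.
\end{restatable}

\begin{restatable}{cor}{primcor}\label{cor:prim}
Primitive length in $\F_n$ is computable for every $n\geq 2$.
\end{restatable}

\noindent An element is \emph{separable} if it lies in a proper free factor. In Eastham's \emph{separability complex} of the rose \cite{Eas}, two conjugacy classes are adjacent when they have representatives differing by a separable element.

\begin{restatable}{cor}{orbitcor}\label{cor:orbits}
Given $w,u_1,\dots,u_k\in\F_n$, one can decide whether $w=\varphi_1(u_1)\cdots\varphi_k(u_k)$ for some $\varphi_1,\dots,\varphi_k\in\Aut(\F_n)$. Distances in the separability complex of the rose are computable.
\end{restatable}

The closest earlier algorithms concern a fixed basis or a single unknown automorphism. Grigorchuk and Kurchanov \cite{GK} compute length with respect to the conjugates of one fixed basis. Clifford and Goldstein \cite{CG} decide whether a finitely generated subgroup contains a primitive element, and Silva and Weil \cite{SW} decide whether it meets a given automorphic orbit when $n=2$. The companion question of \cite{BST}, on palindromic length, was answered recently by different methods (see \cite{Lia} and \cite{DFNT}). Theorem \ref{thm:main} allows any number of unknown automorphisms, related by arbitrary equations. We do not treat inequations, and we obtain no useful bound on the running time.

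Part of the proof parallels Eastham's computation of distances between certain vertices of the separability complex \cite{Eas}. She bounds the number of boundary arcs of a diagram in terms of its area alone. She then uses Whitehead's algorithm to find words which no separable element contains (such words also appear in \cite{BST}), and words which cannot occur together in a separable element. A subword of an arc therefore restricts the regions to which the arc can belong. We use analogues of these two ingredients to modify solutions. A solution of a fixed system consists of boundedly many arcs. A basis that is very far from the standard one contains words which cannot be read in any small proper free factor (Corollary \ref{cor:blocking}). These words locate the part of the solution which travels with that basis, and we apply an automorphism to this part alone.

Several ideas are borrowed. Improving a minimal solution by an automorphism is the shortening argument of Rips and Sela \cite{RS}, and Dahmani and Guirardel \cite{DG} use compactness to turn such an argument into an algorithm. Lemma \ref{lem:reading} is a form of bounded cancellation \cite{Coo}. Proposition \ref{prop:filling} is related to the filling paths of Handel and Mosher \cite{HM3}. Lemma \ref{lem:extension} is modeled on Bulitko's treatment of periodic subwords \cite{Bul}, and the square complexes of the Appendix are variants of Guirardel's core \cite{Gui2}.

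\subsection*{Outline}
Section \ref{sec:background} collects facts about foldings, the free splitting complex, and equations, and reduces Theorem \ref{thm:main} to a statement about nonstandard solutions. In Section \ref{sec:essential} we construct the words used as markers. In Section \ref{sec:deform} we deform a solution until all of its bases are close together. Section \ref{sec:induction} completes the proof by induction on the rank of the constraints. Section \ref{sec:appendix} contains the proof of one proposition about pairs of free splittings.

\section{Background}\label{sec:background}

Here we fix notation and state the published results that we use.

\subsection{Graphs and foldings}\label{sec:graphs}
Let $a=(a_1,\dots,a_n)$ be the standard basis of $\F$, let $\R$ be the rose, and let $T$ be its universal cover, with vertex set $\F$. We write $[g,h]$ for an oriented segment of $T$. Words are reduced, and terms defined for words also apply to the segments they label.

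A \emph{graph} is a finite graph $G$ whose edges are oriented and labeled by the $a_i$, and $|G|$ is its number of edges. A \emph{reading} of a word in $G$ is a path labeled by that word. The graph is \emph{marked} if the labeling $G\to\R$ is a homotopy equivalence. In that case $\F$ acts freely on the universal cover $\widetilde G$, which maps equivariantly to $T$. A marked graph is \emph{taut} if two different letters can be read from each vertex. Its vertices of valence at least three then cut it into at most $3n-3$ \emph{natural edges}. A basis $x$ gives a marked graph $\R_x$ whose petals spell the $x_i$. It becomes taut when $x$ is replaced by a shortest conjugate.

A \emph{fold} of $G$ is a graph obtained from $G$ by finitely many Stallings foldings \cite{Sta}, possibly none. Each folding of a marked graph is a homotopy equivalence, removes one edge, and preserves tautness. The rose $\R$ is a fold of every marked graph. To \emph{fold a subgraph} $H$ is to perform foldings within the image of $H$ for as long as possible.

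\begin{lemma}\label{lem:reading}
Let $\Delta$ be a subgraph of a marked graph $G$. Two lifts of a segment of $T$ to the preimage of $\Delta$ in $\widetilde G$ agree along a subsegment which omits at most $2|\Delta|$ edges. The same holds for two readings of a word in $\Delta$. In particular, if two subwords of a word are readable in $\Delta$ and overlap in more than $2|\Delta|$ letters, then their union is readable in $\Delta$.
\end{lemma}

\begin{proof}
Fold $G$ to $\R$. At each stage the two lifts are geodesics in a tree, so they agree along a subsegment, possibly empty or a point. A folding identifies two edges of the universal cover only if they share a vertex. It therefore adds at most one edge at each end of this subsegment, and it does so only if it identifies two edges of the image of $\Delta$. There are at most $|\Delta|$ such foldings, and at the end the lifts coincide. Two readings of a word can be lifted over the same segment because $\F$ is transitive on the vertices of $T$.
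\end{proof}

The \emph{complexity} of a subgraph of a marked graph is $\sum(2r_i-1)$, where the $r_i$ are the nonzero ranks of its components. It is at most $2n-1$. It does not decrease when we enlarge the subgraph or pass to its image in a fold. It stays the same only if the system of conjugacy classes of nontrivial free factors carried by the components stays the same.

\subsection{The free splitting complex}
A \emph{free splitting} is a minimal action of $\F$ on a simplicial tree, other than a point, with trivial edge stabilizers. It is a \emph{one-edge} splitting if it has one orbit of edges. We consider free splittings up to equivariant homeomorphism, join two by an edge if one collapses to the other, and write $d$ for the path metric. The group $\Aut(\F)$ acts by isometries. The graphs $\R_x$ and all taut graphs define free splittings through their universal covers.

Handel and Mosher \cite{HM} proved that this graph is hyperbolic and that fold paths are uniform reparameterized quasigeodesics. For fold paths with two gates at each vertex, as here, see \cite[Theorem A.12]{BF}. We use the following consequence.

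\begin{thm}[\cite{HM}, \cite{BF}]\label{thm:HM}
There is $\kappa=\kappa(n)$ such that, whenever $G$ is taut, $G'$ is a fold of $G$, and $G''$ is a fold of $G'$, we have
$d(G,G')+d(G',G'')\leq d(G,G'')+\kappa$.
\end{thm}

\begin{lemma}\label{lem:cheap}
Let $G'$ be a fold of a taut graph $G$. If $G'$ is obtained by one folding, or by folding a proper subgraph, then $d(G,G')\leq2$. If $|G'|\geq|G|/2$, then $d(G,G')\leq6$.
\end{lemma}

\begin{proof}
If an edge of $G'$ has only one preimage, then collapsing all other edges of $G$ and of $G'$ gives the same splitting. This proves the first claim. For the second, some edge of $G'$ has at most two preimages. Apply the same observation before, at, and after the folding that identifies them.
\end{proof}

A \emph{face} of a basis is a subgroup generated by all but one of its entries. Two bases are \emph{adjacent} if they have a common face $B$. Their remaining entries $t,t'$ then satisfy $t'\in Bt^{\pm1}B$.

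\begin{lemma}\label{lem:chain}
After increasing $\kappa$, every basis $x$ has a conjugate joined to $a$ by a chain of at most $\kappa(1+d(\R_x,\R))$ adjacencies.
\end{lemma}

\begin{proof}
Refine each vertex of a geodesic from $\R_x$ to $\R$ to a free action. Consecutive actions have a common one-edge collapse. The bases given by the spanning trees of one quotient graph differ, up to conjugacy, by a number of Nielsen moves bounded in terms of $n$, and a Nielsen move is an adjacency. If two graphs share a nonseparating edge, spanning trees avoiding it give bases with conjugate faces. If they share a separating edge, then after conjugation they give bases $(y,y')$ and $(z,z')$ with $\gen y=\gen z$ and $\gen{y'}=\gen{z'}$. Both are adjacent to $(z,y')$.
\end{proof}

The next proposition supplies our automorphisms. It is proved in Section \ref{sec:appendix}.

\begin{restatable}{prop}{untangle}\label{prop:untangle}
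There is a constant $C$ with the following property. Let $S,S'$ be one-edge free splittings, let $U_1,\dots,U_r$ be finite subsets of $\F$, and let $K\geq1$. Suppose there are vertices $v_i\in S$ and $v_i'\in S'$ with
\[\sum_i\sum_{u\in U_i}\big(d_S(v_i,uv_i)+d_{S'}(v_i',uv_i')\big)\leq K.\]
Then some $\alpha\in\Aut(\F)$ agrees with a conjugation on each $U_i$ and satisfies $d(\alpha S,S')\leq CK^4$.
\end{restatable}

\subsection{Equations and endomorphisms}\label{sec:equations}
Makanin proved that solvability of equations in $\F$ is decidable \cite{Mak1}, and so is the universal theory of $\F$ \cite{Mak2}. We also need control on solutions in terms of parameters. A \emph{cut equation} in parameters $X$ and variables $M$ is a finite set of equations $x^{\pm1}=w(M)$, where $x\in X$ and $w$ is a word in $M$ and constants.

\begin{thm}[{\cite[Theorem 8]{KM1}, see also \cite[Section 3]{KM2}}]
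From a finite system $E(X,Y)=1$ one can compute finitely many cut equations $\Pi$, each with a tuple of words $Q(M)$, such that the following hold.
\begin{enumerate}
\item If $U$ is a tuple in $\F$ and $E(U,Y)=1$ is solvable, then some $\Pi$ has a solution with $X=U=Q(M)$ in which neither $Q(M)$ nor any right-hand side of $\Pi$ has cancellation.
\item For each $\Pi$ there is a tuple of words $P(M)$ such that $E(Q(M),P(M))=1$ for all solutions of $\Pi$ in $\F$.
\end{enumerate}
\end{thm}

A tuple $P$ as in (2) can be found by search, since the universal theory is decidable. In (1), the variables occurring in $\Pi$ or $Q$ are subwords of entries of $U^{\pm1}$, and the others may be set to $1$. This gives the form we need.

\begin{cor}\label{cor:pieces}
There is a computable number $k(E)$ such that, if $E(U,Y)=1$ is solvable, it has a solution whose entries are products of at most $k(E)$ letters and subwords of entries of $U^{\pm1}$.
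\end{cor}

\begin{thm}[\cite{MV}]\label{thm:MV}
A strictly ascending chain of subgroups of $\F_n$, each the fixed subgroup of a set of automorphisms, has length at most $2n$.
\end{thm}

\begin{thm}[\cite{Tur}]\label{thm:Turner}
If $\varphi$ is an injective endomorphism of $\F$, then $\bigcap_k\varphi^k(\F)$ is a free factor. In particular, $\varphi$ is onto if its fixed subgroup lies in no proper free factor.
\end{thm}

\subsection{Nonstandard solutions}
We avoid computing a bound on the shortest solution by using the completeness theorem. Fix $n$, and let $\mathcal T$ be the theory with the following axioms:
\begin{itemize}
\item Zermelo set theory with choice;
\item the results of Sections \ref{sec:graphs}--\ref{sec:equations} in ranks up to $n$, with valid numerals for $\kappa$ and $C$;
\item for each system $E$, Corollary \ref{cor:pieces} with the numeral $k(E)$;
\item for each system of equations with no solution in $\F_n$, the sentence saying so.
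\end{itemize}
These axioms are recursively enumerable, and they are true in $V_{\omega+\omega}$.

\begin{restatable}{thm}{transfer}\label{thm:transfer}
If a constrained system has a solution in the group $\F_n$ of some model of $\mathcal T$, then it has a solution in the actual group $\F_n$.
\end{restatable}

\mainthm*

\begin{proof}[Proof assuming Theorem \ref{thm:transfer}]
Search simultaneously for a solution and for a proof from $\mathcal T$ that there is none. A proposed solution can be checked by Stallings foldings, and whatever $\mathcal T$ proves about $\F_n$ is true. If there is no solution, then there is none in any model of $\mathcal T$, so a proof exists by completeness.
\end{proof}

From here to the end of Section \ref{sec:induction} we work in a model $\M$ of $\mathcal T$. Words, graphs, subgroups, and automorphisms are those of $\M$, so a word may have nonstandard length. The numbers $0,1,2,\dots$ are \emph{standard}, and \emph{boundedly many} means a standard number. A set is \emph{internal} if it belongs to $\M$. Sets defined using the word ``standard'' need not be internal, and we apply induction and minimization over the numbers of $\M$ only to internal sets.

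\section{Essential words}\label{sec:essential}

Throughout this section, $x$ is a basis such that $\R_x$ is taut and $d(\R_x,\R)$ is nonstandard. We follow a carefully chosen fold path from $\R_x$ for a standard amount of time and study the words readable along it.

For $1\leq k\leq 2n-1$, let $s_k(G)$ be the least number of edges in a subgraph of $G$ of complexity at least $k$. If $G$ is taut, then $s_{2n-1}(G)=|G|$. Put $L=12n+2\kappa+10$ and $H_0=\R_x$. For standard $j$, let $H_{j+1}$ minimize $s_k$ among the folds of $H_j$ within distance $L$ of $H_j$, where $k\equiv j \pmod{2n-1}$.

Each $H_j$ is at standard distance from $\R_x$, hence at nonstandard distance from $\R$. Consider a step with $k=2n-1$. Lemma \ref{lem:cheap} gives $|H_{j+1}|\leq\lceil|H_j|/2\rceil$. It also gives $d(H_j,H_{j+1})>L-2$, since one more folding is possible. By Theorem \ref{thm:HM}, such a step increases the distance from $\R_x$ by at least $L-2-\kappa$, and between two such steps the distance drops by at most $\kappa$. Thus $d(\R_x,H_j)\to\infty$.

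A number is \emph{short} if it is less than every $|H_j|$, and \emph{long} otherwise. We apply these terms to words and graphs by counting edges. Standard numbers are short, and so is a sum of boundedly many short numbers.

Among the short subgraphs of all the $H_j$, choose one, $K\subset H_{j_0}$, of greatest complexity $k_0$. Then $k_0\leq 2n-2$. Let $j_1<j_2<\cdots$ be the indices beyond $j_0$ that are congruent to $k_0+1$. Let $G_t$ be obtained from $H_{j_t}$ by folding the image of $K$, and put $V_t=|G_t|$. The index $t$ is always standard. Each $G_{t+1}$ is a fold of $G_t$, and the distances $d(\R_x,G_t)$ are standard and tend to infinity. Every $V_t$ is long, and every long number exceeds $V_t$ for large $t$. Let $A$ be the core of the image of $K$ in $G_1$. It is a folded graph, possibly empty or disconnected.

\begin{lemma}\label{lem:max}
Let $G$ be a fold of $G_t$ with $d(G_t,G)\leq12n+2$. Then $A$ embeds in $G$. Every short subgraph of $G$ containing $A$ is obtained from $A$ by adding trees, each of which meets $A$ in at most one vertex.
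\end{lemma}

\begin{proof}
The graph $G$ is a fold of $H_{j_t}$ within distance $L$, so $s_{k_0+1}(G)\geq s_{k_0+1}(H_{j_t+1})$, which is long. Hence every short subgraph containing the image of $A$ carries the same system of free factors as $A$. Since $A$ is folded, both claims follow.
\end{proof}

\begin{definition}
An \emph{$A$-word} is a word which is empty or readable in $A$. A word is \emph{legal} if it is readable in some $G_t$. A legal word is \emph{peripheral} if it has the form $uWv$, with $u,v$ short and $W$ an $A$-word. Otherwise it is \emph{essential}.
\end{definition}

\noindent Subwords of peripheral words are peripheral. A legal word that is readable in a short subgraph as in Lemma \ref{lem:max} is peripheral.

\begin{lemma}\label{lem:absorb}
Let $G$ be a fold of $G_t$ with $d(G_t,G)\leq12n-2$. Any reading in $G$ of an $A$-word longer than $2V_t$ maps into $A$ in some fold of $G$ within distance $4$ of $G$.
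\end{lemma}

\begin{proof}
By Lemma \ref{lem:reading}, the reading agrees at some vertex with a reading in $A$. Cut it there into two paths starting in $A$, and treat them in turn. Let $h$ be one of them, and let $h_0$ be its longest initial part for which $A\cup h_0$ has complexity $k_0$. Fold the proper subgraph $A\cup h_0$. This moves distance at most $2$ and carries $h_0$ into $A$. If $h_0\neq h$, the next edge of $h$ becomes an edge outside $A$ with both ends in $A$, contradicting Lemma \ref{lem:max}.
\end{proof}

\begin{lemma}\label{lem:peripheral}
\leavevmode
\begin{enumerate}
\item If $WuW'$ is legal, $W$ and $W'$ are long $A$-words, and $u$ is peripheral, then $WuW'$ is an $A$-word. Hence a legal concatenation of boundedly many peripheral words is peripheral.
\item A legal word with a short period is peripheral.
\item If $\tau\subset T$ is a legal segment and $\tau\cap g\tau$ is short for all $g\neq1$, then $\tau$ is peripheral.
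\item An essential word has the form $umv$, where $u$ and $v$ are peripheral, $m$ is long, and all long prefixes and suffixes of $m$ are essential.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose first that $u$ is short. Read the word in $G_t$ for large $t$, and apply Lemma \ref{lem:absorb} to $W$ and to $W'$. Now $u$ labels a short path with both ends in $A$, and this path lies in $A$ by Lemma \ref{lem:max}. If $u$ is long, apply this case twice.

(2) Let the period be $p$. We may assume the word is long, and we read it in $G_t$ for large $t$. By Lemma \ref{lem:reading} the reading agrees somewhere with its shift by $p$, so it contains a cyclically reduced loop of length $p$. This loop lies in $A$, so the word is an $A$-word.

(3) A reading of $\tau$ in $G_t$ crosses each long natural edge completely at most once. It therefore consists of at most $3n$ paths in the union of the short natural edges and at most $3V_t$ further edges. So $3n$ disjoint $A$-words cover all but $4V_t$ letters of $\tau$. The least number of letters left uncovered by $3n$ disjoint $A$-words does not depend on $t$, so it is short. Now apply (1).

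(4) If the word has a long peripheral prefix, it begins with $u_0W$, where $u_0$ is short and $W$ is a long $A$-word. Extend $W$ as far as possible and remove $u_0W$. By (1), what remains is essential and has no long peripheral prefix. Repeat at the other end.
\end{proof}

The following proposition plays the role that Whitehead's cut vertex criterion plays in \cite{Eas}.

\begin{prop}\label{prop:filling}
Let $\sigma\subset T$ be an essential segment. There are $g_1,\dots,g_r\in\F$, with $r\leq n$, such that each $\sigma\cap g_i\sigma$ is long and no proper free factor contains all the $g_i$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the set of $g$ for which $\sigma\cap g\sigma$ is long. It contains a nontrivial element by Lemma \ref{lem:peripheral}(3). Choose $g_1,g_2,\ldots\in\Gamma$, each outside the smallest free factor containing its predecessors. After at most $n$ steps this factor $B$ contains $\Gamma$. Suppose toward a contradiction that $B\neq\F$.

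Let $Z$ be the image of $\sigma$ in $T/B$. Its rank is less than $n$, so its branch vertices and the ends of $\sigma$ cut it into at most $3n$ arcs. Each arc is the image of a subsegment of $\sigma$ on whose edges the projection is injective. Since $\Gamma\subset B$, Lemma \ref{lem:peripheral}(3) shows that each arc is peripheral. Write each long arc as $uWv$. From now on, take $t$ so large that $\sigma$ is readable in $G_t$ and that these words $W$ and the segments $\sigma\cap g_i\sigma$ are longer than $2V_t$.

Fix a lift of $\sigma$ for the first such $t$, and let $\sigma_t\subset\widetilde G_t$ denote it and its later images. By Lemma \ref{lem:reading}, $\sigma_t$ meets each $g_i\sigma_t$. So the fundamental group of the image of $\sigma_t$ in $\widetilde G_t/B$ is a free factor of $B$ containing the $g_i$. It must equal $B$, which means that $B\sigma_t$ is connected.

\medskip
\noindent\textbf{Case 1: for some $t$, the image $H$ of $\sigma_t$ in $G_t$ is a proper subgraph.} Fold $H$. The connected set $B\sigma_t$ lies in one component of the preimage of $H$, and this component now embeds in $T$. The reading of $\sigma$ therefore factors through $Z$. Apply Lemma \ref{lem:absorb} to each of the words $W$. We reach a fold within distance $2+12n$ of $G_t$ in which the image of $\sigma$ is short. Thus $\sigma$ is peripheral, a contradiction.

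\medskip
\noindent\textbf{Case 2: $\sigma_t$ maps onto $G_t$ for all $t$.} Choose short subgraphs $K_t\subset G_t$ recursively. We require that $K_t$ contain $A$, the branch vertices, the images of the ends of $\sigma_t$, and the image of $K_{t-1}$, and that its complement consist of boundedly many long open arcs. Let $\widehat S_t$ be the splitting obtained from $\widetilde G_t$ by collapsing the components of the preimage of $K_t$, and let $X_t\subset\widehat S_t$ be the image of $B\sigma_t$. Every edge of $\widehat S_t$ is crossed by a translate $g\sigma_t$, and $gB$ is determined by the edge because $\Gamma\subset B$. So every edge lies in exactly one of the subtrees $gX_t$, $gB\in\F/B$.

Let $\Sigma_t$ be the bipartite graph which joins each coset $gB$ to those vertices of $gX_t$ that lie in another translate as well. This is a tree, the skeleton of \cite{Gui1}, and it has boundedly many orbits of edges. The foldings induce equivariant maps $\Sigma_t\to\Sigma_{t+1}$ that are the identity on $\F/B$. They are onto, since $\Sigma_{t+1}$ is the convex hull of $\F/B$. For large $t$ they are therefore bijective on orbits. By Lemma \ref{lem:max}, a vertex with nontrivial stabilizer has the same stabilizer as its image. Once the number of vertex orbits with trivial stabilizer stops decreasing, the maps are isomorphisms.

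Write $\F=B*B'$, and identify $\F/B$ with a vertex orbit of the Bass--Serre tree $S_B$ of this free product. Replace each vertex $v$ of $\widehat S_t$ by a copy of the convex hull in $S_B$ of $\{gB: v\in gX_t\}$, attaching the edges of $gX_t$ at the point $gB$. The resulting tree has trivial edge stabilizers. Collapsing the new edges gives $\widehat S_t$. Collapsing the old edges gives a tree which depends only on $\Sigma_t$, and which has no fixed point because it maps equivariantly to $S_B$. Passing to minimal subtrees, we find one splitting within distance $3$ of $G_t$ for all large $t$. This contradicts $d(\R_x,G_t)\to\infty$.
\end{proof}

\begin{cor}\label{cor:blocking}
Let $\Delta$ be a short subgraph of any marked graph, and suppose its components have rank less than $n$. Then no essential word is readable in $\Delta$.
\end{cor}

\begin{proof}
Lift a reading of an essential segment $\sigma$ to a component of the preimage of $\Delta$. By Lemma \ref{lem:reading}, each $g$ with $\sigma\cap g\sigma$ long stabilizes this component. The stabilizer is a proper free factor, contradicting Proposition \ref{prop:filling}.
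\end{proof}

\section{Deforming a solution}\label{sec:deform}

In this section we show that any solution can be changed into one that is assembled from boundedly many faces.

\begin{definition}
A \emph{configuration} is a set $X$ of boundedly many elements of $\F$, together with a list of bases contained in $X$ which includes $a$. A \emph{deformation} is a map $\theta:X\to\F$ such that
\begin{enumerate}
\item $\theta(gh)=\theta(g)\theta(h)$ whenever $g,h,gh\in X$;
\item for each face $B$ of a listed basis, $\theta$ agrees on $X\cap B$ with a homomorphism $B\to\F$;
\item $\theta$ fixes $a$ and takes each listed basis to a basis.
\end{enumerate}
\end{definition}

\noindent The image of a configuration is a configuration, and deformations compose. They preserve adjacency of listed bases by (2). We can force them to preserve boundedly many given equations by adding $1$, inverses, and partial products to $X$, and we do so without comment.

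A basis is \emph{linked} if it is joined to $a$ by boundedly many adjacencies. An element is \emph{tame} if it is a product of boundedly many elements, each lying in a face of a linked basis.

\begin{restatable}{thm}{tamethm}\label{thm:tame}
Every configuration has a deformation $\theta$ such that all elements of $\theta(X)$ are tame and each listed basis is sent to a conjugate of a linked basis by a tame element.
\end{restatable}

Most of the work goes into the following proposition.

\begin{restatable}{prop}{shorten}\label{prop:shorten}
If $x$ is a listed basis and $d(\R_x,\R)$ is nonstandard, then some deformation $\theta$ satisfies $d(\R_{\theta(x)},\R)<d(\R_x,\R)$.
\end{restatable}

To prove it, add to the configuration a conjugate of each listed basis whose rose is taut, together with the conjugator. We may then assume that $\R_x$ is taut, and we need only check (3) for bases with taut roses. We use the notation of Section \ref{sec:essential}. The argument has four steps.

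\medskip
\begin{enumerate}[wide, labelindent=0pt]
\item[{\bf Step 1:}] We find an automorphism $\alpha$ which moves $x$ toward $a$ and acts by conjugation at the places where we will cut.
\item[{\bf Step 2:}] We use essential words as markers to define a rewriting rule. It applies $\alpha$ to legal stretches of a word and leaves the rest alone.
\item[{\bf Step 3:}] We check that the rule is a deformation, proving Proposition \ref{prop:shorten}.
\item[{\bf Step 4:}] We bring all the bases close to $a$ and solve again for the other elements.
\end{enumerate}

\subsection{Step 1: The automorphism}
Choose an edge $e_t$ in a longest natural edge of $G_t$, and let $S_t$ be the one-edge splitting obtained by collapsing all other edges. This natural edge has length at least $V_t/3n$. Hence $e_t\notin A$, and a reduced path of length at most $4V_t$ crosses $e_t$ at most $12n+2$ times.

Call two vertices of the trees $\widetilde G_1,\widetilde G_2,\dots$ equivalent if the distance between their images in $S_t$ is bounded, for all large $t$, by one standard number. A \emph{site} is an equivalence class. The group $\F$ acts on sites, and the two ends of a short path have the same site.

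Let $\sigma$ be a long legal segment and $p$ a vertex of $\sigma$. Two lifts of $\sigma$ give lifts of $p$ which, by Lemma \ref{lem:reading}, are at most $4V_t$ apart in $\widetilde G_t$ for large $t$. They therefore define one site $\omega(\sigma,p)$. It does not change if $\sigma$ is replaced by a long subsegment containing $p$. Moreover,
\begin{equation}\label{eq:site}
\omega(\sigma,p)=\omega(\sigma,q)\quad\text{if $[p,q]\subset\sigma$ is peripheral.}
\end{equation}
Indeed, by Lemma \ref{lem:reading}, a reading of $[p,q]$ in $G_t$ lies in $A$ except for at most $3V_t$ edges at each end.

Let $N$ be the kernel of $\F\to\Hmod$.

\begin{lemma}\label{lem:alpha}
Let $\Omega$ be a union of boundedly many orbits of sites. There are $\alpha\in\Aut(\F)$, acting trivially on $\Hmod$, and a map $c:\Omega\to N$ such that
\[c(g\omega)=\alpha(g)\,c(\omega)\,g^{-1}\qquad\text{and}\qquad d(\R_{\alpha(x)},\R)<d(\R_x,\R).\]
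\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_r$ represent the orbits. The stabilizer of $\omega_i$ has a subset $U_i$ of standard size such that every automorphism fixing $U_i$ pointwise fixes the stabilizer pointwise. Otherwise, adding elements one at a time would give a chain contradicting Theorem \ref{thm:MV}.

By the definition of a site, there are standard $t_0$ and $K$ such that Proposition \ref{prop:untangle} applies to $S_{t_0}$ and $S_t$ for all $t\geq t_0$. We obtain automorphisms $\alpha_t$ with $d(\alpha_tS_{t_0},S_t)\leq CK^4$, where $\alpha_t$ acts on $U_i$ as conjugation by some $c_{t,i}$. There is an infinite set of $t$ on which the action of $\alpha_t$ on $\Hmod$ and the cosets $c_{t,i}N$ are constant. For $t<t'$ in this set, put $\alpha=\alpha_{t'}\alpha_t^{-1}$. It acts trivially on $\Hmod$. It acts on $U_i$, and hence on the stabilizer of $\omega_i$, as conjugation by $c_i=\alpha(c_{t,i})^{-1}c_{t',i}\in N$. So $c(g\omega_i)=\alpha(g)c_ig^{-1}$ is well defined.

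Finally, $d(\alpha S_t,S_{t'})\leq2CK^4$, so Theorem \ref{thm:HM} gives
\begin{align*}
d(\R_{\alpha(x)},\R)&\leq d(\R_x,G_t)+2CK^4+2+d(G_{t'},\R)\\
&\leq d(\R_x,\R)-d(\R_x,G_{t'})+d(\R_x,G_t)+2CK^4+2+\kappa.
\end{align*}
Fix $t$ and take $t'$ large.
\end{proof}

\subsection{Step 2: The rewriting rule}

\begin{definition}
A \emph{pattern} is a connected subgraph of a marked graph in which no short connected subgraph has rank $n$, together with boundedly many distinguished vertices. These must include all vertices of valence other than two and cut the pattern into \emph{arcs} with reduced labels.
\end{definition}

\noindent A pattern has boundedly many arcs, although a path may run over them a nonstandard number of times.

\begin{lemma}\label{lem:neutral}
Suppose a legal word is read in a pattern as a concatenation of peripheral parts of arcs, all but the first and last of which are whole arcs. Then the word is peripheral.
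\end{lemma}

\begin{proof}
Only boundedly many different parts occur. Write each long one as $uWv$, with $u,v$ short and $W$ an $A$-word. The short arcs form a short subgraph. By Corollary \ref{cor:blocking} and Lemma \ref{lem:peripheral}(1), the stretches left by deleting the words $W$ are peripheral. By Lemma \ref{lem:peripheral}(1) again, the subword from the start of one $W$ to the end of the next is an $A$-word. These $A$-words have long overlaps, so their union is an $A$-word by Lemma \ref{lem:reading} and internal induction. The whole word is thus a concatenation of three peripheral words.
\end{proof}

\begin{lemma}\label{lem:rewrite}
Suppose we are given boundedly many patterns and sites. There are $\alpha$ and $c$ as in Lemma \ref{lem:alpha}, with $c$ defined on the given sites, and an internal map $\Phi$ from oriented segments of $T$ to $N$ with the following properties.
\begin{enumerate}[label=(\alph*)]
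\item $\Phi[q,p]=\Phi[p,q]^{-1}$ and $\Phi(g\gamma)=g\Phi(\gamma)g^{-1}$.
\item $\Phi(\gamma)=1$ if $\gamma$ has no essential subsegment.
\item If $\gamma=[p,q]$ is long and legal and has the label of an arc of one of the patterns, then $\Phi(\gamma)=c(\omega(\gamma,p))^{-1}c(\omega(\gamma,q))$.
\item If a segment $\gamma=\gamma_1\cdots\gamma_l$ can be read in one of the patterns so that each $\gamma_i$ runs over one arc, then $\Phi(\gamma)=\Phi(\gamma_1)\cdots\Phi(\gamma_l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Markers.} For each oriented arc with an essential prefix, choose one such prefix $P$ and write $P=umv$ as in Lemma \ref{lem:peripheral}(4). The initial vertex of $m$ is the \emph{port} at that end of the arc. If there are no such arcs, take $\Phi=1$; then (c) follows from \eqref{eq:site}. Otherwise let $\lambda$ be the least length of the words $m$. The \emph{markers} are the prefixes of length $\lambda$ of the words $m$ and $m^{-1}$. There are boundedly many, and their long prefixes are essential.

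There is a long number $\eta\leq\lambda$ with the following property.
\begin{enumerate}
\item[(M1)] If a marker is a word of length $\ell\leq\eta$ followed by a prefix of a marker, then $\ell$ is short.
\end{enumerate}
If not, one pair of markers would admit such a long $\ell$ below every long number. Two values $\ell_1<\ell_2\leq\lambda/2$ give the first half of the second marker the period $\ell_2-\ell_1$. The least period of this half would then be short, contradicting Lemma \ref{lem:peripheral}(2).

Now fix $G=G_t$ and $V=V_t$, with $t$ so large that all the prefixes $P$ and all legal arcs are readable in $G$, and the following holds.
\begin{enumerate}
\item[(M2)] The prefix of length $\eta$ of a marker never has the form $uWv$, with $W$ an $A$-word and $|u|,|v|\leq3V$.
\end{enumerate}
This is possible because, for an essential word, the least value of $\max(|u|,|v|)$ is long. In particular $\lambda>6V$.

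\medskip
\noindent\textbf{Definition of $\Phi$.} An \emph{occurrence} in a segment $\gamma$ is a subsegment $o$, oriented in either direction, which is labeled by a marker. Its initial vertex $p$ is its \emph{foot}, and its site is $\omega(o,p)$. Apply Lemma \ref{lem:alpha} to the orbits of these sites, the given sites, and the sites at the ends of the long legal arcs. Write $c(o)$ for the value of $c$ at the site of $o$. The map $o\mapsto c(o)$ is internal, as there are boundedly many orbits of occurrences.

A \emph{zone} of $\gamma$ is a maximal subsegment readable in $G$ which contains an occurrence. By Lemma \ref{lem:reading}, distinct maximal readable subsegments overlap in at most $2V$ edges, so each occurrence lies in exactly one zone. For a zone $Z$, let $o_Z^-$ and $o_Z^+$ be occurrences in $Z$ whose feet come first and last along $\gamma$. Ties do not matter, because an occurrence in $Z$ with foot $p$ has site $\omega(Z,p)$. Define
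\[\Phi(\gamma)=\prod_Z c(o_Z^-)^{-1}c(o_Z^+),\]
with the zones taken in order. Properties (a) and (b) are immediate. In (c), if $\gamma$ is peripheral then both sides are trivial. Otherwise $\gamma$ is a single zone. Its first foot lies between $p$ and the port at that end, so it has site $\omega(\gamma,p)$ by \eqref{eq:site}. The same holds at $q$.

\medskip
\noindent\textbf{Proof of (d).} Call the endpoints of the $\gamma_i$ \emph{junctions}. Zones containing no junction contribute equally to the two sides. So let $Z$ be a maximal readable subsegment of $\gamma$ which contains a junction. The junctions cut $Z$ into \emph{pieces}. Call a piece \emph{major} if it is essential and longer than $2V$.

Suppose a major piece of $\gamma_i$ ends at a junction. Then a prefix $P$ was chosen at that end of the arc. By Lemma \ref{lem:reading} and the maximality of $Z$, the piece contains $P$ and is a zone of $\gamma_i$. Conversely, a zone of $\gamma_i$ containing a junction is a major piece of exactly one such $Z$. It therefore suffices to show that the contribution of $Z$ is the product of the contributions of its major pieces.

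An essential whole arc is longer than $2V$. So a piece which is not major is either peripheral, or has length at most $2V$ and lies at an end of $Z$. If $Z$ has no major piece, then by Lemma \ref{lem:neutral} it is peripheral apart from $2V$ edges at each end. By (M2) it contains no occurrence, as required.

Now suppose $Z$ has major pieces. At an end of a major piece which is a junction, the extreme occurrence in the piece has the same site as the port, by \eqref{eq:site}. The stretch between the facing ports of two successive major pieces is peripheral by Lemma \ref{lem:neutral}, so these ports have the same site. Hence the product over the major pieces telescopes. By symmetry, it remains to show that $o_Z^-$ and $o_Y^-$ have the same site, where $Y$ is the first major piece.

Suppose $Y$ does not begin at a junction. Then it is the first piece of $Z$ and it ends at a junction. It contains the prefix $P=umv$ chosen at that end, and the marker taken from $m^{-1}$ has its foot at least $\lambda$ before the junction. So the foot of $o_Z^-$ is also at least $\lambda$ before the junction. Thus $o_Z^-$ lies in $Y$, and we are done.

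Suppose $Y$ begins at a junction, and let $p$ be the port there. The foot of $o_Z^-$ lies at some distance $\ell\geq0$ before $p$. By Lemma \ref{lem:neutral}, the part of $Z$ before $p$ is peripheral apart from an initial segment of length at most $2V$. If the foot lies in the peripheral part, then \eqref{eq:site} applies. Otherwise $o_Z^-$ points forward, since $\lambda>2V$. Then $\ell<\eta$ by (M2). A marker begins at $p$, so $\ell$ is short by (M1), and \eqref{eq:site} applies again.
\end{proof}

\subsection{Step 3: Bases go to bases}

\shorten*

\begin{proof}
We apply Lemma \ref{lem:rewrite} to the following patterns and sites.
\begin{enumerate}[label=(\roman*)]
\item For $g,h,gh\in X$, the tripod in $T$ spanned by $1,g,gh$, with these points and its center distinguished.
\item The based Stallings graph of each face of a listed basis. It becomes a marked graph when a petal is attached for the remaining entry.
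\item Each segment $[1,x_i]$, as a single arc, and the site $\omega_0$ of the lift of the base vertex of $\R_x$ over $1\in T$.
\item For each other listed basis $y$ such that $\R_y$ is taut and some $[1,y_i]$ contains an essential segment $\sigma$, the data in the next paragraph.
\end{enumerate}

Let $g_1,\dots,g_r$ be given by Proposition \ref{prop:filling} for $\sigma$. Choose a fold $\Delta_y$ of $\R_y$ such that $|\Delta_y|$ is long but $2|\Delta_y|$ is less than the length of each $\sigma\cap g_j\sigma$. Since $\Delta_y$ is taut and long, its short subgraphs have rank less than $n$. Let $\tilde\sigma$ be a lift of $\sigma$ to $\widetilde\Delta_y$, and write $\tilde p\in\tilde\sigma$ for the lift of $p\in\sigma$. By Lemma \ref{lem:reading}, there are vertices $p_j,q_j\in\sigma$ with $\tilde q_j=g_j\tilde p_j$. Distinguish their images, the base vertex, and the branch vertices of $\Delta_y$. We take the pattern $\Delta_y$, the segments between any two of the points $p_j,q_j$ as single arcs, and the sites $\omega(\sigma,p_j)$. Since $q_j$ lies in the long segment $\sigma\cap g_j\sigma$, we have $\omega(\sigma,q_j)=g_j\omega(\sigma,p_j)$.

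Now define $\theta(g)=\Phi[1,g]\,g$. By (a) and (d) for the tripods, $\Phi[1,gh]=\Phi[1,g]\Phi[g,gh]$. This says that $\theta(gh)=\theta(g)\theta(h)$.

More generally, let $\Delta$ be a based pattern, and map its universal cover to $T$ so that a lift $b$ of the base vertex goes to $1$. For lifts $p,q$ of distinguished vertices, let $\Psi(p,q)$ be the product of the values of $\Phi$ on the arcs of the geodesic from $p$ to $q$. By (a), we have $\Psi(p,q)\Psi(q,q')=\Psi(p,q')$, and
\[\beta(g)=\Psi(b,gb)\,g\]
is a homomorphism on $\pi_1(\Delta)\leq\F$. By (d), $\beta(g)=\theta(g)$ whenever $g$ can be read as a based loop. Applied to (ii), this proves condition (2) for a deformation.

Next consider $x$. If $x_i$ is long, then (c) gives
\[\theta(x_i)=c(\omega_0)^{-1}c(x_i\omega_0)\,x_i=c(\omega_0)^{-1}\alpha(x_i)\,c(\omega_0).\]
The same formula holds if $x_i$ is short, because then $\theta(x_i)=x_i$ and $x_i\omega_0=\omega_0$. So $\theta(x)$ is a conjugate of $\alpha(x)$. It is a basis, and it satisfies the required inequality.

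A basis whose entries contain no essential word is fixed, by (b). This includes $a$. Finally, let $y$ be as in (iv). The pattern $\Delta_y$ gives an endomorphism $\beta$ of $\F$ with $\beta(y)=\theta(y)$. If $p,q$ are among the points $p_j,q_j$, then
\[\Psi(\tilde p,\tilde q)=\Phi[p,q]=c(\omega(\sigma,p))^{-1}c(\omega(\sigma,q)).\]
Here we use (d), and then (c) or \eqref{eq:site} according as $[p,q]$ is long or short. Hence the element $h=\Psi(b,\tilde p)\,c(\omega(\sigma,p))^{-1}$ is the same for all these points $p$. Put $c_j=c(\omega(\sigma,p_j))$. The identity $\Psi(b,g_j\tilde p_j)=\beta(g_j)\Psi(b,\tilde p_j)g_j^{-1}$ now reads
\[h\,\alpha(g_j)\,c_j\,g_j^{-1}=\beta(g_j)\,h\,c_j\,g_j^{-1}.\]
So the endomorphism $g\mapsto\alpha^{-1}(h^{-1}\beta(g)h)$ fixes every $g_j$. It acts trivially on $\Hmod$, so its image has rank $n$ and it is injective. By Theorem \ref{thm:Turner} it is onto. Therefore $\beta$ is an automorphism and $\theta(y)$ is a basis.
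\end{proof}

\subsection{Step 4: Tame solutions}

\begin{lemma}\label{lem:subword}
Subwords of tame elements are tame.
\end{lemma}

\begin{proof}
Tame elements are closed under products and inverses, and $[1,gh]\subset[1,g]\cup g[1,h]$. So it suffices to treat a prefix of an element $g$ in a face of a linked basis $y$. When $g$ is spelled in the basis $y$, its prefixes lie in that face and are tame. Suppose two linked bases share a face $B$. In either spelling, the prefixes of $g$ meet exactly the cosets of $B$ on the geodesic from $B$ to $gB$ in the HNN splitting with vertex group $B$. So if the prefixes are tame in one spelling, they are tame in the other. Follow the chain from $y$ to $a$.
\end{proof}

\tamethm*

\begin{proof}
Let $x$ be a listed basis. The deformations form an internal set, so one of them minimizes $d(\R_{\theta(x)},\R)$. By Proposition \ref{prop:shorten} the minimum is standard, and by Lemma \ref{lem:chain} a conjugate of $\theta(x)$ is linked. Apply $\theta$, and add the conjugator and the chain of bases to the configuration. All later deformations preserve these. Doing this for each basis of the original list, we may assume that every listed basis has the form $y=g_yy^\circ g_y^{-1}$ with $y^\circ$ linked.

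If $w\in X$ lies in a face of $y$, then $w_y=g_y^{-1}wg_y$ lies in a face of $y^\circ$ and is tame. Regard the $w_y$ as parameters, and regard the $g_y$ and the elements of $X$ as unknowns. Impose the products in $X$, the equations $w=g_yw_yg_y^{-1}$, and the equations fixing $a$. This is a standard system and it is solvable. Each of its solutions is a deformation, since it acts by conjugation on each listed basis and its faces. By Corollary \ref{cor:pieces} and Lemma \ref{lem:subword}, it has a tame solution.
\end{proof}

Theorem \ref{thm:tame} holds in every rank from $2$ to $n$. It also holds in rank one, if tame elements are taken to be the standard powers of the generator. Indeed, a standard system of linear equations over $\Z$ that is solvable in $\M$ has a standard solution.

\section{Removing the constraints}\label{sec:induction}

Theorem \ref{thm:tame} replaces constraints of rank $n$ by constraints of rank $n-1$. To continue, we must apply it inside a free factor without disturbing the rest of the solution.

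\begin{lemma}\label{lem:extension}
Let $(z,z^*)$ be a basis of $\F$, let $B=\gen z$, and let $X\subset\F$ be a set of standard size containing this basis. Let $B_1,\dots,B_r$ be boundedly many free factors, none containing a conjugate of $B$. There is a configuration in $B$ containing $X\cap B$, with $z$ in the role of $a$, which has the following property. For each of its deformations $\theta_0$, there is a map $\theta:X\to\F$ which equals $\theta_0$ on $X\cap B$, fixes $z^*$, respects the products in $X$, and agrees on each $X\cap B_j$ with a homomorphism $B_j\to\F$.
\end{lemma}

\begin{proof}
Label graphs by the basis $(z,z^*)$. Let $\Delta$ range over the based Stallings graphs of the $B_j$ and the tripods of the products in $X$. Distinguish the base vertices, the three given points of each tripod, and all branch vertices. Delete the edges labeled by $z^*$, and call a remaining component \emph{special} if it contains a distinguished vertex. The other components are intervals or points.

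A special component $K$ has boundedly many \emph{terminals}, by which we mean vertices that are distinguished or lie on a deleted edge. Choose a root of $K$. Let $H\leq B$ be the fundamental group of $K$ at the root, and let $u_p\in B$ label a path in $K$ from the root to the terminal $p$. The group $H$ is a free factor of a conjugate of some $B_j$, or is trivial. So it is a proper free factor of $B$. Paths in $K$ from $p$ to $q$ have labels in $u_p^{-1}Hu_q$. List all the triples $(u_p,H,u_q)$, together with $(1,\{1\},b)$ and $(b,\{1\},1)$ for $b\in(X\cap B)\cup\{1\}$.

Put into the configuration the outer entries of all triples. For each $H$, list a basis of $B$ extending a basis of $H$. Suppose the cosets $u^{-1}Hv$ and $u'^{-1}H'v'$ of two triples meet. Their intersection is a coset $bJ$, where $J=v^{-1}Hv\cap v'^{-1}H'v'$ is a free factor and so has rank at most $n$. Write $b$, and $bj$ for each $j$ in a basis of $J$, in the two forms $u^{-1}hv=u'^{-1}h'v'$. Add these elements $h,h'$ and these equations to the configuration.

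A deformation $\theta_0$ agrees on each $H$ with a homomorphism $\psi_H$. Define $f:B\to B$ by
\[f(u^{-1}hv)=\theta_0(u)^{-1}\psi_H(h)\,\theta_0(v)\qquad(h\in H)\]
on the listed cosets, and as the identity elsewhere. On an intersection $bJ$, each of the two formulas is a constant times a homomorphism of $J$. They agree at $b$ and at the elements $bj$, so they coincide. Thus $f$ is well defined, $f(1)=1$, and $f(b^{-1})=f(b)^{-1}$ for all $b\in B$.

Define $\theta$ by applying $f$ to each maximal $z$-subword of a reduced word. The formula for $f$ is multiplicative on paths between terminals of a special component, and a reduced path between distinguished vertices crosses any other component completely. So $\theta$ is multiplicative on paths in $\Delta$ between distinguished vertices. This gives the last two properties, and the first two are clear.
\end{proof}

\transfer*

\begin{proof}
A \emph{framed system} consists of finitely many variables, equations without coefficients, memberships $w\in\gen z$, and $n$-tuples of variables called \emph{frames}. We require that each tuple $z$ be part of a frame. We also require that the equations and memberships imply, in any group, that all frames generate the same subgroup. A \emph{solution} is an assignment in $\F$ which satisfies the system and makes the frames bases. The \emph{rank} of a membership is the number of entries of $z$. Memberships of rank zero are regarded as equations.

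A constrained system gives a framed one. Treat $a$ as a frame of variables, and replace each constraint that $x$ be a basis by the memberships $x_i\in\gen a$ and $a_i\in\gen x$. Since $\Aut(\F)$ is transitive on bases, solvability is unchanged, both in $\M$ and outside it.

Let $\mathcal S$ be a standard framed system with a solution in $\M$, and identify the variables with their values. Choose a membership $w\in\gen z$ of greatest rank $k$, let $(z,z^*)$ be a frame containing $z$, and put $B=\gen z$. Call a membership $w'\in\gen{z'}$ \emph{current} if $\gen{z'}=gBg^{-1}$ for some $g$. For each current membership, introduce variables for $g$, for $z''=g^{-1}z'g$, and for $w''=g^{-1}w'g$, with their defining equations. The subgroups $B_j$ of the other memberships are free factors of rank at most $k$ not conjugate to $B$, so they contain no conjugate of $B$.

Apply Lemma \ref{lem:extension}, with $X$ large enough to record all variables and equations. Add the bases $z''$ to the resulting configuration in $B$, and apply Theorem \ref{thm:tame} there. We obtain a new assignment $\theta$ which fixes $(z,z^*)$ and satisfies the equations and the memberships that are not current. In $B$, each $\theta(w'')$ is tame, and each $\theta(z'')$ is a conjugate by a tame element of a basis linked to $z$.

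These last facts can be recorded by boundedly many new variables, equations, and memberships of rank $k-1$. After reordering, an adjacency between bases $y$ and $y'$ of $B$ is recorded by
\[y_i\in\gen{y_1',\dots,y_{k-1}'},\qquad y_i',u,v\in\gen{y_1,\dots,y_{k-1}}\quad(i<k),\qquad y_k'=uy_k^{\pm1}v.\]
A tame element is recorded by writing it as a product of elements of faces, or as a standard power of $z$ if $k=1$. In any group, the recorded conditions imply that every $y$ in the chains and every $z''$ generates $\gen z$, and that $w''\in\gen z$. In particular they imply the current memberships.

Replace the current memberships by these conditions, and add the tuples $(y,z^*)$ as frames. The result is a standard framed system $\mathcal S'$ which implies $\mathcal S$. The new assignment is a solution of $\mathcal S'$ in $\M$, because the frame $(z,z^*)$ is still a basis. The system $\mathcal S'$ has fewer memberships of rank $k$ than $\mathcal S$, and none of greater rank.

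After boundedly many repetitions we reach a framed system with no memberships. Setting $a$ equal to the standard basis turns it into an ordinary system of equations with a solution in $\M$. By the last family of axioms of $\mathcal T$, it has a solution in the actual group $\F_n$. This solves the original system.
\end{proof}

\primcor*

\begin{proof}
The element $w$ is a product of $k$ primitive elements exactly when $w=x_1^{(1)}\cdots x_1^{(k)}$ for some bases $x^{(1)},\dots,x^{(k)}$. Apply Theorem \ref{thm:main} for each $k$ up to the word length of $w$.
\end{proof}

\orbitcor*

\begin{proof}
For the first statement, use the equation $w=u_1(x^{(1)})\cdots u_k(x^{(k)})$, where the $x^{(i)}$ are constrained to be bases. For the second, $[v]$ and $[w]$ are at distance at most $k$ exactly when $gwg^{-1}=vs_1\cdots s_k$ for some $g$, some bases $x^{(i)}$, and some $s_i\in\gen{x^{(i)}_1,\dots,x^{(i)}_{n-1}}$.
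\end{proof}

\section{Appendix}\label{sec:appendix}

Here we prove Proposition \ref{prop:untangle}. This section does not involve the model $\M$. We need the following theorem of Matou\v{s}ek, Sedgwick, Tancer, and Wagner.

\begin{thm}[{\cite[Theorem 1.2]{MSTW}}]\label{thm:MSTW}
There is an absolute constant $C_0$ with the following property. Take two systems of disjoint properly embedded arcs in a compact surface, orientable or not, with $m$ arcs in total. Then some homeomorphism fixing the boundary pointwise takes the first system to one which crosses the second at most $C_0m^4$ times.
\end{thm}

\untangle*

\begin{proof}
We may assume that $r\geq1$ and $S\neq S'$. A \emph{carrier} for $(S,S')$ is a CAT(0) square complex with a cocompact $\F$-action and two orbits of hyperplanes, such that the hyperplanes in each orbit are disjoint and the two dual trees are $S$ and $S'$. Its hyperplanes are finite trees with trivial stabilizers.

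\medskip
\noindent\textbf{Constructing a carrier.} Let $Y\subset S\times S'$ be the union of the orbits of the points $y_i=(v_i,v_i')$. Each edge of $S$ or $S'$ divides $Y$ in two and so defines a wall. Let $\mathcal X$ be the dual CAT(0) cube complex \cite{Sag}. Walls from the same tree do not cross, so $\mathcal X$ has dimension at most two, and its squares correspond to crossing pairs of walls.

To see that $\mathcal X$ is cocompact, make $Y$ into a connected graph with finitely many orbits of edges. Each wall $W$ cuts finitely many edges; let $\partial W$ be the set of their endpoints. If $W$ and $W'$ cross, then $W$ separates two points of $\partial W'$ or $W'$ separates two points of $\partial W$. Otherwise no edge would leave the quadrant which avoids both $\partial W$ and $\partial W'$. So there are finitely many orbits of crossing pairs, and $\mathcal X$ is a carrier.

For each $u\in U_i$, choose a geodesic edge path from $y_i$ to $uy_i$. Color its edges and their translates red. There are at most $K$ orbits of red edges, and each $\gen{U_i}$ preserves a connected red subgraph, possibly a single vertex.

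\medskip
\noindent\textbf{Removing a square.} Suppose an edge $e$ lies in exactly one square $Q$, and say that $e$ is dual to a hyperplane of $S$. Delete the interiors of $e$, of $Q$, and of their translates. What remains is a deformation retract, hence is CAT(0). The hyperplanes of $S$ lose a leaf, and their dual tree is unchanged. Each hyperplane of $S'$ falls into two halves, which are dual to a tree $\widehat S$ with two orbits of edges.

The side of $Q$ opposite $e$ survives, so the two halves give adjacent edges of $\widehat S$. Folding these edges gives $S'$, and folding them partway gives a common refinement of $\widehat S$ and $S'$. At least one of the two one-edge collapses of $\widehat S$ has no fixed point. If only one does, it is the minimal subtree of $\widehat S$ and maps isomorphically to $S'$. Keep an orbit of halves whose dual tree has no fixed point, and collapse the edges dual to the other orbit. This restriction quotient \cite{CS} is a carrier with fewer orbits of squares. In it, $S'$ is unchanged, or else has been replaced by a splitting within distance $2$, in which case we could have kept either half.

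A finite tree with an edge has a leaf, so a square can always be removed if there is one. A carrier without squares is a tree collapsing to both $S$ and $S'$. Therefore
\begin{equation}\label{eq:squares}
d(S,S')\leq2q+2\quad\text{if some carrier has $q$ orbits of squares.}
\end{equation}

Now remove squares, in either direction, only when $e$ is not red and the hyperplane being split crosses a red edge. When there is a choice, keep a half crossing the smaller number of red edges. Each change of splitting then reduces the number of red orbits, so $S$ and $S'$ move a total distance of at most $2K$. Each $\gen{U_i}$ still preserves a connected red subgraph. We may thus assume that no such removal is possible. By \eqref{eq:squares} we may also assume that a square remains. If exactly one orbit of hyperplanes crossed red edges, a leaf of the other would permit a removal. So two cases are left.

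\medskip
\noindent\textbf{Case 1: there are no red edges.} Then each $\gen{U_i}$ is elliptic in $S$ and in $S'$. Decompose the vertex groups of $S$ to obtain a Grushko decomposition
\[\F=A_1*\cdots*A_l*\gen{t_1}*\cdots*\gen{t_p}\]
relative to the $\gen{U_i}$. The associated splitting, with a central vertex, $l$ spokes, and $p$ loops, has a common refinement with $S$. Do the same for $S'$. By the uniqueness in Grushko's theorem, the two decompositions have the same $p$ and conjugate factors $A_j$. So some $\alpha$ carries the first to the second and acts on each $A_j$ by a conjugation. Then $d(\alpha S,S')\leq4$.

\medskip
\noindent\textbf{Case 2: every edge lying in exactly one square is red.} Cut a small triangle from each corner of each square of $\mathcal X/\F$. Glue the resulting octagons along the edges that are not red and lie in exactly two squares of $\mathcal X$. This gives a compact surface $\Sigma$, possibly disconnected. The two hyperplanes are trees whose leaves lie on red edges, and together they cross at most $K$ red edges. They therefore meet $\Sigma$ in two systems of disjoint arcs, with at most $2K$ arcs in total. Let $h$ be the homeomorphism given by Theorem \ref{thm:MSTW} on the components of $\Sigma$.

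Replace a small cone neighborhood of each vertex $v$ of $\mathcal X$ by the mapping cylinder of an equivariant map from its link to a Cayley tree of the stabilizer of $v$. We obtain a simply connected space $\mathcal X'$ with a free $\F$-action. The interior of $\Sigma$ is open in $\mathcal X'/\F$, and $h$ extends by the identity to a homeomorphism of $\mathcal X'/\F$. Let $\alpha$ be an automorphism that it induces. Each $\gen{U_i}$ preserves a connected subset of $\mathcal X'$ whose image is fixed pointwise by $h$. So $\alpha$ agrees with a conjugation on $U_i$.

A lift of $h$ takes the hyperplanes of $S$ to a family of connected separating sets dual to $\alpha S$. These meet the hyperplanes of $S'$ in at most $C_0(2K)^4$ orbits of points. Build a carrier for $(\alpha S,S')$ from the orbit of a point of $\mathcal X'$ lying in neither family. Disjoint members of the two families give walls that do not cross, so this carrier has at most $C_0(2K)^4$ orbits of squares. The proposition follows from \eqref{eq:squares}.
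\end{proof}

\end{document}
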